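\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\fM}{\mathfrak M}
\DeclareMathOperator{\diam}{diam}

\newtheorem*{prob}{Problem}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Smooth realization of commuting maps]{Smooth realization of commuting maps: the case of algebraic $\Z^d$-actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the smooth realization problem for mixing algebraic $\Z^d$-actions with Noetherian dual, $d\geq 2$: such an action is isomorphic to a $C^\infty$ action on a closed manifold, with some invariant Borel probability measure, if and only if the underlying group is a torus. In particular, neither the invertible $\times2,\times3$ action nor Ledrappier's example has a smooth model. More generally, if an ergodic automorphism commutes with a non-invertible ergodic map, then the natural extension of the pair has no smooth model.
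\end{abstract}

\section{Introduction}

The smooth realization problem, which goes back to von Neumann, asks which measure-preserving systems occur in differentiable dynamics. We say that a probability-preserving $\Z^d$-action has a \emph{smooth model} if it is measurably isomorphic to an action by $C^\infty$ diffeomorphisms of a closed manifold with an invariant Borel probability measure. The dimension is arbitrary and the measure may be singular. The following problem was taken up by Katok and Thouvenot \cite{KT}.

\begin{prob}
Which ergodic $\Z^d$-actions have a smooth model?
\end{prob}

For $d=1$ the answer is known: finite entropy is necessary, and it is sufficient by the work of Lind and Thouvenot \cite{LT}. The variant in which the measure must be a smooth volume is a different problem, for which a zero entropy counterexample was recently announced in \cite{OAI}.

For $d\geq2$, Katok and Thouvenot used slow entropy to construct actions without a smooth model. Their examples cannot even be realized by Lipschitz maps of a compact space of finite box dimension. Hochman \cite{Ho} obtained a similar obstruction for infinite measures. It is also known that the entropy of the elements of a smooth action is a subadditive and piecewise linear function \cite{Hu,BRHW}. See \cite{KKW} for a survey of slow entropy. To our knowledge, the obstructions found so far are all of this kind: they measure the growth of orbits.

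These obstructions say nothing about two basic examples, each taken with its Haar measure:
\begin{itemize}
\item[(E1)] the invertible $\times 2,\times 3$ action on the solenoid dual to $\Z[1/6]$;
\item[(E2)] Ledrappier's example \cite{Led}, the shift action of $\Z^2$ on
\[
\{x\in \mathbb F_2^{\Z^2}\mid x_{i,j}+x_{i+1,j}+x_{i,j+1}=0 \text{ for all } i,j\}.
\]
\end{itemize}
Both are Lipschitz actions on spaces of finite box dimension. Their entropy functions are piecewise linear norms, and each of their non-trivial elements has a smooth model.

In this paper we settle the problem for the class of algebraic actions to which these examples belong. An \emph{algebraic $\Z^d$-action} is an action by automorphisms of a compact metrizable abelian group $X$, with Haar measure. The dual of $X$ is a module over $\Z[u_1^{\pm1},\dots,u_d^{\pm1}]$, and we call the action \emph{Noetherian} if this module is finitely generated. All expansive algebraic actions are Noetherian \cite{Sch}.

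\begin{thm}\label{thm:alg}
Let $d\geq2$. A mixing Noetherian algebraic $\Z^d$-action on $X$ has a smooth model if and only if $X$ is a finite-dimensional torus.
\end{thm}

The obstruction behind Theorem \ref{thm:alg} requires no algebraic structure.

\begin{thm}\label{thm:endo}
Let $S$ and $T$ be commuting ergodic measure-preserving maps of a standard probability space. Assume that, modulo null sets, $S$ is invertible and $T$ is not. Then the natural extension of $(S,T)$ to a $\Z^2$-action has no smooth model.
\end{thm}

The ergodicity of $S$ cannot be dropped. If $S$ is the identity and $T$ is the doubling map, then the Smale--Williams solenoid is a smooth model.

\begin{cor}\label{cor:ca}
Let $F$ be a surjective cellular automaton on a one-dimensional full shift with the uniform Bernoulli measure. If $F$ is not invertible modulo null sets, then the natural extension of the action generated by $F$ and the shift has no smooth model.
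\end{cor}

For (E1) and (E2) we also exclude all non-trivial smooth factors. The same holds for a third family:
\begin{itemize}
\item[(E3)] the action on ${\rm SL}(n,k)/\Gamma$ of the group $\Z^{n-1}$ of diagonal matrices whose entries are powers of a uniformizer $\varpi$. Here $n\geq3$, $k$ is a non-archimedean local field, and $\Gamma$ is a lattice.
\end{itemize}

\begin{thm}\label{thm:ex}
Every measurable equivariant map from one of the actions {\rm (E1)}, {\rm (E2)}, {\rm (E3)} to a $C^\infty$ action on a closed manifold is almost everywhere constant.
\end{thm}

In particular, none of these actions is topologically conjugate to the restriction of a smooth action to an invariant set. All the above results follow from the next statement, in which $h$ need not be injective.

\begin{thm}\label{thm:main}
Let $a,b$ be commuting ergodic automorphisms of a standard probability space $(Y,\nu)$. Let $\zeta$ be a measurable partition such that
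\begin{equation}\label{eq:zeta}
a\zeta=\zeta,\qquad b\zeta\geq\zeta,\qquad \bigvee_{n\geq0}b^n\zeta=\epsilon_Y,\qquad H(b\zeta\mid\zeta)<\infty .
\end{equation}
Let $f,g$ be commuting $C^\infty$ diffeomorphisms of a closed manifold $M$, and let $h:Y\to M$ be a measurable map with $ha=fh$ and $hb=gh$ almost everywhere. Then $h$ is measurable with respect to $b^n\zeta$ for every $n\in\Z$.
\end{thm}

\subsection{The method}
The main idea comes from Zhang's proof of Zimmer's conjecture for co-compact lattices in ${\rm SL}(n,\mathbb C)$ \cite[Section 5]{Zh}; see also \cite{ABZ}. There, a leafwise measure is carried by a graph over a root group, and this graph is read in normal form coordinates and rescaled. The resulting shape is invariant under the kernel of a Lyapunov functional, hence constant along the leaf. The graph therefore has many affine symmetries, and their structure leads to a contradiction. This argument is related to \cite{EL} and to the use of normal forms in \cite{KK,KKRH}. The use of an ergodic centralizer to make a finite-dimensional object constant goes back to Margulis \cite{Mar}. When both actions are algebraic, rigidity of measurable isomorphisms was proved in \cite{KiS,KKS}.

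We apply this idea with the root group replaced by an atom of $\zeta$, which is a Cantor set. The symmetries then form a linear representation of a subgroup of a profinite group. We conclude from the fact that a linear group has no small subgroups.

In \cite{Zh} the relevant fiberwise leaf is one-dimensional, so the rescaling is by a single number. Our leaves have arbitrary dimension, and the powers of $f$ could a priori distort them without bound. The main new step is Proposition \ref{prop:tight}, which excludes this. A distortion of size $R$ would cut a plaque into at least $R^{\delta}$ pieces, while entropy allows only $R^{o(1)}$.

\subsection{Further extensions}
We do not answer the Problem for general actions, and two natural questions remain open even for (E1) and (E2). First, we use polynomial normal forms, so we do not exclude models of class $C^{1+\epsilon}$. Second, we do not decide whether these systems can be \emph{factors} of smooth actions.

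\subsection*{Notation}
We use Rokhlin's theory of measurable partitions \cite{Ro}. We write $\beta\leq\beta'$ if $\beta'$ refines $\beta$, and $\epsilon_Y$ for the partition of $Y$ into points. The atom of $\beta$ at $y$ is $\beta(y)$, and its conditional measure is $\nu^\beta_y$. Relations between partitions are understood modulo null sets. We discard an invariant null set whenever convenient, so that countably many almost sure relations hold everywhere.

\section{Preliminary}

Except in Subsection \ref{sub:appl}, we keep the hypotheses of Theorem \ref{thm:main}. We set $\zeta_n=b^n\zeta$ and $\mu=h_*\nu$. The measure $\mu$ is invariant under $f$ and $g$, and it is $g$-ergodic. A partition of $M$ and its pullback by $h$ are denoted by the same letter. We let $\theta$ be the partition of $Y$ into the fibers of $h$, so that $b\theta=\theta$.

\subsection{Stable manifolds}
For $x\in M$ we set
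\[
W(x)=\Big\{x'\in M \;\Big|\; \limsup_{n\to\infty}\tfrac1n\log d(g^nx,g^nx')<0\Big\}.
\]
For $\mu$-a.e.\ $x$, this \emph{leaf} is an injectively immersed Euclidean space. Its dimension $m$ is the number of negative Lyapunov exponents of $g$, and we allow $m=0$. Each leaf is given its manifold topology and its induced Riemannian distance. Both $f$ and $g$ map leaves diffeomorphically onto leaves.

The following is \cite[Proposition 3.1]{LS} together with \cite[Lemma 3.1.1, Corollary 5.3]{LY}, applied to $g^{-1}$. For $m=0$ one takes the partition into points and uses Ruelle's inequality.

\begin{prop}\label{prop:xi}
There is a measurable partition $\xi$ of $(M,\mu)$ such that:
\begin{enumerate}
\item for a.e.\ $x$, the atom $\xi(x)$ is a relatively compact subset of $W(x)$ containing a neighborhood of $x$ in $W(x)$;
\item $g\xi\geq\xi$;
\item $H(g\xi\mid\xi)=h_\mu(g)<\infty$.
\end{enumerate}
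\end{prop}

We set $\xi_n=g^n\xi$. The function $\diam\xi_n(x)$ is non-increasing in $n$. It has the same distribution as $\diam g^n(\xi(x))$, which tends to $0$. Hence
\begin{equation}\label{eq:diam}
\diam \xi_n(x)\to0\quad\text{as } n\to+\infty,\text{ for a.e. }x .
\end{equation}

\subsection{Polynomial functions on a leaf}
Let $\chi_1<\dots<\chi_s<0$ be the negative exponents of $g$, and let $T_xW(x)=\bigoplus_i E^i_x$ be the Oseledets splitting. We give the weight $|\chi_i|$ to linear coordinates on $E^i_x$. A polynomial map between two such spaces is \emph{sub-resonance} if its $i$-th component has weighted degree at most $|\chi_i|$ for every $i$. Constant terms are allowed. We use the following result of Kalinin and Sadovskaya \cite[Theorem 2.5]{KS}.

\begin{prop}\label{prop:nf}
On a conull set there is a measurable family of diffeomorphisms $H_x:W(x)\to T_xW(x)$, with $H_x(x)=0$, such that the maps
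\[
H_{gx}\,g\,H_x^{-1},\qquad H_{fx}\,f\,H_x^{-1},\qquad H_{x'}H_x^{-1}\quad (x'\in W(x))
\]
are sub-resonance polynomials. The $H_x$ may be taken of class $C^r$ for any prescribed finite $r$.
\end{prop}

We fix such a family with $r>\chi_1/\chi_s$. Let $V(x)$ be the space of functions $P\circ H_x$ on $W(x)$, where $P$ is a real polynomial of weighted degree at most $|\chi_1|$. For $m=0$, let $V(x)$ consist of the constants. Composition with a sub-resonance map does not increase the weighted degree. Therefore:
\begin{itemize}
\item $V(x)$ has finite constant dimension and depends only on the leaf $W(x)$;
\item $V(x)$ contains the constants and the coordinates of $H_x$;
\item $\varphi\mapsto\varphi\circ f$ maps $V(fx)$ onto $V(x)$, and likewise for $g$.
\end{itemize}

\begin{lemma}\label{lem:jets}
There are constants $\Lambda,\lambda>0$, a finite measurable function $C_0$, and a measurable family of seminorms $|\cdot|_x$ on $V(x)$ vanishing exactly on the constants, such that for a.e.\ $x$, all $n\geq0$ and all $\varphi\in V(g^nx)$,
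\[
e^{-\Lambda n}|\varphi|_{g^nx}\leq|\varphi\circ g^n|_x\leq C_0(x)e^{-\lambda n}|\varphi|_{g^nx}.
\]
\end{lemma}

\begin{proof}
Assume $m>0$. The polynomials $P$ above have ordinary degree less than $r$, so an element of $V(x)$ is determined by its $r$-jet at $x$. Fix a continuous norm on the bundle of $r$-jets of functions on $M$. The jets of functions on $W(x)$ at $x$ form a quotient of its fiber at $x$. Let $|\varphi|_x$ be the quotient norm of the jet of $\varphi-\varphi(x)$. Since $M$ is compact, composition with $g^{\pm1}$ changes these norms by a bounded factor. This gives the first inequality.

Composition with $g$ is thus a bounded cocycle on the leafwise jets that vanish at the base point. It preserves the filtration by order of vanishing. On the successive quotients it acts by the symmetric powers, of orders $1,\dots,r$, of the transpose of $Dg|_{TW}$. The exponents of a bounded block triangular cocycle are those of its diagonal blocks, so they are all at most $\chi_s$. The second inequality follows with $\lambda=|\chi_s|/2$.
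\end{proof}

\subsection{Two entropy lemmas}
For an automorphism $T$ and a countable partition $\cP$, we write $\cP^-=\bigvee_{i\geq0}T^{-i}\cP$. The first lemma is standard; compare \cite[Section 3]{LY}.

\begin{lemma}\label{lem:mono}
Assume that $T\beta\geq\beta$, $H(T\beta\mid\beta)<\infty$ and $H(\cP)<\infty$. Then $\gamma=\beta\vee\cP^-$ satisfies $H(T\gamma\mid\gamma)\geq H(T\beta\mid\beta)$.
\end{lemma}

\begin{proof}
By the chain rule,
\begin{align*}
nH(T\beta\mid\beta)&\leq H(T^n\beta\vee T\cP\vee\dots\vee T^n\cP\mid\beta)\\
&=\sum_{k=0}^{n-1}H\Big(T\beta\vee T\cP\;\Big|\;\beta\vee\bigvee_{0\leq i<k}T^{-i}\cP\Big).
\end{align*}
The terms of the sum decrease to $H(T\gamma\mid\gamma)$. Divide by $n$ and let $n\to\infty$.
\end{proof}

\begin{lemma}\label{lem:P}
There is a countable partition $\cP$ of $(M,\mu)$ with $H(\cP)<\infty$ such that
\[
\xi\leq\xi_{-1}\vee\cP\qquad\text{and}\qquad \xi\leq\cP^-=\bigvee_{i\geq0}g^{-i}\cP .
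\]
\end{lemma}

\begin{proof}
Inside each atom of $\xi_{-1}$, number the atoms of $\xi$ by decreasing conditional measure. The number of an atom is at most the inverse of its conditional measure. Since $H(\xi\mid\xi_{-1})<\infty$, the logarithm of this number is integrable, so the partition that it defines has finite entropy. Let $\cP$ be the join of this partition with a finite entropy generator for $g$ \cite{Ro}. Then $\xi\leq\xi_{-1}\vee\cP$.

Set $\gamma=\xi\vee\cP^-$, so that $g\gamma=\gamma\vee g\cP$. By Lemma \ref{lem:mono} and Proposition \ref{prop:xi}(3),
\[
H(g\cP\mid\gamma)\geq h_\mu(g)=H(g\cP\mid\cP^-).
\]
As $\gamma\geq\cP^-$, equality holds. By the chain rule, $\bigvee_{i=1}^ng^i\cP$ has the same conditional entropy given $\gamma$ as given $\cP^-$. So it is conditionally independent of $\gamma$ given $\cP^-$, for every $n$. Since $\cP$ is a generator, every measurable set is conditionally independent of $\gamma$ given $\cP^-$. Hence $\gamma=\cP^-$.
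\end{proof}

\subsection{A profinite extension}
The function $y\mapsto\nu^\zeta_y(\zeta_1(y))$ is $a$-invariant, and it is positive because $H(\zeta_1\mid\zeta)<\infty$. So it is constant. Hence there is an integer $q\geq1$ such that each atom of $\zeta_n$ splits into $q$ atoms of $\zeta_{n+1}$ of equal conditional measure.

\begin{lemma}\label{lem:ext}
There exist:
\begin{itemize}
\item a compact metric probability space $Z$ and a metrizable profinite group $K$;
\item an ergodic automorphism $\hat a$ of $(\hat Y,\hat\nu)=Z\times(K,{\rm Haar})$ commuting with the right action $(z,k)u=(z,ku)$ of $K$;
\item a factor map $\pi:(\hat Y,\hat\nu,\hat a)\to(Y,\nu,a)$ such that $\pi^{-1}\zeta$ is the partition into $K$-orbits.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Z$ be a compact metric model of $Y/\zeta$. Number measurably the $q$ atoms of $\zeta_{n+1}$ in each atom of $\zeta_n$, for $n\geq0$. By \eqref{eq:zeta}, this identifies $Y$ with $Z\times\Sigma$, where $\Sigma=\{1,\dots,q\}^\N$ carries the uniform measure. Since $a$ preserves every $\zeta_n$, it has the form $a(z,t)=(az,c(z)t)$. Here $c(z)$ lies in the profinite group of automorphisms of the rooted $q$-ary tree.

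By the theorem of Mackey and Zimmer \cite[Corollary 3.8]{Zi}, $c$ is cohomologous to a cocycle with values in a closed subgroup $K$ for which $\hat a(z,k)=(az,c(z)k)$ is ergodic on $Z\times K$. We change the numbering accordingly. The $K$-orbit of $t$ is an $a$-invariant function on $Y$, so one orbit is conull. This orbit is closed, hence equal to $\Sigma$. Fix $t_0\in\Sigma$ and set $\pi(z,k)=(z,kt_0)$.
\end{proof}

\section{Proof of the main theorems}

\subsection{From stable plaques to $\zeta$}
We consider the increasing sequence of partitions of $Y$
\[
\eta=\zeta\vee\xi,\qquad \eta_n=b^n\eta=\zeta_n\vee\xi_n .
\]
The map $h$ sends each atom of $\eta$ into a bounded part of one leaf. Everything rests on the following proposition, which is proved in Sections \ref{sec:dist} and \ref{sec:shape}.

\begin{prop}\label{prop:main}
For a.e.\ $y$, the measure $h_*\nu^\eta_y$ is a Dirac measure. Equivalently, $\theta\leq\eta$.
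\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cP$ be given by Lemma \ref{lem:P}. By Proposition \ref{prop:main},
\[
\zeta\vee\theta\leq\zeta\vee\xi\leq\zeta\vee\cP^-\leq\zeta\vee\theta,
\]
so these partitions coincide. As $b\theta=\theta$, Lemma \ref{lem:mono} gives $H(\zeta_1\mid\zeta\vee\theta)\geq H(\zeta_1\mid\zeta)$. By the chain rule,
\[
H(\zeta_n\mid\zeta\vee\theta)=nH(\zeta_1\mid\zeta\vee\theta)\geq H(\zeta_n\mid\zeta),\qquad n\geq1 .
\]
Thus $\zeta_n$ and $\theta$ are conditionally independent given $\zeta$. Since $\zeta_n$ increases to $\epsilon_Y$, we obtain $\theta\leq\zeta$. Applying $b^n$, we get $\theta\leq\zeta_n$ for all $n\in\Z$.
\end{proof}

\subsection{The applications}\label{sub:appl}
We first record a consequence of Theorem \ref{thm:main}.

\begin{lemma}\label{lem:nomodel}
Let $a,b$ be commuting ergodic automorphisms of $(Y,\nu)$. If a partition $\zeta\neq\epsilon_Y$ satisfies the first three conditions in \eqref{eq:zeta}, then the action generated by $a,b$ has no smooth model.
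\end{lemma}

\begin{proof}
Suppose that $h$ is an isomorphism onto a smooth model. Then $b$ has finite entropy. For every finite partition $\mathcal Q\leq b\zeta$,
\[
H(\mathcal Q\mid\zeta)\leq H\Big(\mathcal Q\;\Big|\;\bigvee_{i\geq1}b^{-i}\mathcal Q\Big)\leq h_\nu(b).
\]
Hence $H(b\zeta\mid\zeta)<\infty$. By Theorem \ref{thm:main}, the injective map $h$ is $\zeta$-measurable. This contradicts $\zeta\neq\epsilon_Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:endo}]
The natural extension is the space $Y$ of sequences $(z_i)_{i\geq0}$ with $Tz_{i+1}=z_i$. Let $a,b$ be the maps induced by $S,T$. They are ergodic, being inverse limits of ergodic maps. Let $\zeta$ be the partition defined by $z_0$, so that $b^n\zeta$ is defined by $z_n$. We have $a\zeta=\zeta$ because $S$ is invertible, and $\zeta\neq\epsilon_Y$ because $T$ is not. Lemma \ref{lem:nomodel} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ca}]
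The map $F$ preserves the uniform measure \cite{Hed}. Let $S$ be the shift, and let $T=FS^j$ with $j$ larger than the radius of $F$. For a cylinder $A$, the set $T^{-n}A$ depends on coordinates that tend to infinity with $n$. So $T$ is mixing. The pairs $(S,T)$ and $(S,F)$ have the same natural extension up to a change of generators, and Theorem \ref{thm:endo} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg}]
An action on a torus is its own smooth model. Conversely, let $\alpha$ be the action, and let $\fM$ be the dual module over $R=\Z[u_1^{\pm1},\dots,u_d^{\pm1}]$, where $u^n$ acts by composition with $\alpha^n$. Suppose that $\fM$ is finitely generated as an abelian group. Its torsion subgroup is then finite and invariant, hence trivial by mixing, and $X$ is a torus. So we assume that $\fM$ is not a finitely generated group, and show that there is no smooth model.

We use a valuation argument in the spirit of Bieri and Strebel \cite{BS}. The module $\fM$ has a finite filtration whose quotients are of the form $R/\mathfrak p$ with $\mathfrak p$ prime. One of them, say $A$, is not a finitely generated group. So the image $t\in A$ of some $u_i^{\pm1}$ is not integral over the prime ring $A_0$ of $A$. Then $t^{-1}$ is not a unit of $A_0[t^{-1}]$, and it lies in a maximal ideal of this ring. By \cite[7.1.7]{EGA}, the corresponding local ring is dominated by a discrete valuation ring of the fraction field of $A$. We obtain a discrete valuation $v$ with $v\geq0$ on $A_0$ and $v(t)<0$.

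The homomorphism $\Z^d\to\Z$, $n\mapsto v(u^n)$, is non-zero. Let $R^+\subset R$ be the subring generated by the $u^n$ with $v(u^n)\geq0$. It is Noetherian, being the monoid ring of $\Z^{d-1}\times\Z_{\geq0}$. The valuation $v$ is bounded below on every finitely generated $R^+$-submodule of $A$, but not on $A$. Hence $A$ is not finitely generated over $R^+$, and neither is $\fM$.

Let $\fM_0\neq\fM$ be the $R^+$-submodule generated by a finite set of $R$-generators of $\fM$. Choose $p\in\Z^d\setminus\{0\}$ with $v(u^p)=0$, which is possible as $d\geq2$. Choose $n$ with $v(u^n)<0$. Then
\[
u^p\fM_0=\fM_0,\qquad u^n\fM_0\supset\fM_0,\qquad \bigcup_{k\geq0}u^{kn}\fM_0=\fM .
\]
Let $\zeta$ be the partition of $X$ into cosets of the non-trivial subgroup $\fM_0^\perp$. The maps $a=\alpha^p$ and $b=\alpha^{-n}$ are mixing, and Lemma \ref{lem:nomodel} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
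The actions (E1) and (E2) are mixing. For (E1), take $\fM=\Z[1/6]$ and $\fM_0=\Z[1/3]$, and let $a,b^{-1}$ be dual to multiplication by $3$ and by $w=2$. For (E2), take $\fM=\mathbb F_2[t^{\pm1},(1+t)^{-1}]$ and $\fM_0=\mathbb F_2[t^{\pm1}]$, and let $a,b^{-1}$ be dual to multiplication by $t$ and by $w=1+t$.

In both cases the partition $\zeta$ into cosets of $\fM_0^\perp$ satisfies \eqref{eq:zeta}, with $H(b\zeta\mid\zeta)=\log2$. By Theorem \ref{thm:main}, the Fourier transform of any bounded function of $h$ is supported in $\bigcap_n w^n\fM_0=\{0\}$. So $h$ is constant.

For (E3), take
\[
a={\rm diag}(\varpi,\varpi,\varpi^{-2},1,\dots,1),\qquad b={\rm diag}(\varpi,\varpi^{-1},1,\dots,1).
\]
For $i\in\Z$, let $U_i$ be the compact group of matrices ${\rm Id}+xE_{1,2}$ with $|x|\leq|\varpi|^{2i}$. Then $a$ commutes with $U_0$, and $b^iU_0b^{-i}=U_i$. These groups have finite index in one another and shrink to the identity as $i\to+\infty$. So the partition into $U_0$-orbits satisfies \eqref{eq:zeta}. By the Howe--Moore theorem \cite{HM}, $a$, $b$ and $\bigcup_iU_i$ are ergodic. By Theorem \ref{thm:main}, $h$ is invariant under every $U_i$, hence constant.
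\end{proof}

\section{Bounded distortion along the orbits of $a$}\label{sec:dist}

For $y\in Y$ we write $V(y)$ and $|\cdot|_y$ for $V(h(y))$ and $|\cdot|_{h(y)}$.

\subsection{The size of a polynomial on a plaque}
Let $\beta$ be a partition whose atoms are mapped by $h$ into relatively compact subsets of leaves. Let $S_\beta(y)\subset W(h(y))$ be the support of $h_*\nu^\beta_y$ in the leaf topology. It is compact and depends only on the atom $\beta(y)$. Almost surely $h(y)\in S_\beta(y)$, and $S_{\beta'}(y)\subset S_\beta(y)$ if $\beta'\geq\beta$.

We use this for the partitions $\eta_n$ and
\[
\eta^j:=a^{-j}\eta=\zeta\vee f^{-j}\xi,\qquad j\in\Z .
\]
Write $S_n=S_{\eta_n}$. For $\varphi\in V(y)$ we define the seminorms
\[
\|\varphi\|_{n,y}=\diam\varphi(S_n(y)),\qquad \|\varphi\|_y=\|\varphi\|_{0,y},\qquad \|\varphi\|^j_y=\diam\varphi(S_{\eta^j}(y)).
\]
The first one is non-increasing in $n$. By equivariance,
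\begin{equation}\label{eq:equiv}
\|\varphi\|_{n,y}=\|\varphi\circ g^n\|_{b^{-n}y},\qquad \|\varphi\|^j_y=\|\varphi\circ f^{-j}\|_{a^jy}.
\end{equation}
Let $I(y)\subset V(y)$ be the kernel of $\|\cdot\|_y$. For $R\geq0$ we set
\[
B(y,R)=\big\{p\in W(h(y)) \;\big|\; |\varphi(p)-\varphi(h(y))|\leq R\|\varphi\|_y\text{ for all }\varphi\in V(y)\big\}.
\]

\begin{lemma}\label{lem:norms}
There are finite measurable functions $C_1,L_0$ such that the following holds for a.e.\ $y$.
\begin{enumerate}
\item The kernel of $\|\cdot\|_{n,y}$ equals $I(y)$ for all $n\in\Z$. The kernel of $\|\cdot\|^j_y$ is contained in $I(y)$ for all $j\in\Z$.
\item $\|\varphi\|_{n,y}\geq C_1(y)^{-1}e^{-2\Lambda n}\|\varphi\|_y$ for all $n\geq0$ and $\varphi\in V(y)$.
\item $B(y,e^{\lambda L/4})\subset\xi_{-L}(h(y))$ for all integers $L\geq L_0(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The kernel of $\|\cdot\|_{n,y}$ increases with $n$. By \eqref{eq:equiv}, the distribution of its dimension does not depend on $n$. So the kernel does not depend on $n$.

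Fix $j$. The atom of $f^{-j}\xi$ at $h(y)$ contains a neighborhood of $h(y)$ in the leaf. By \eqref{eq:diam}, we have $\eta_n(y)\subset\eta^j(y)$ for large $n$. On the set where this inclusion holds, $\eta_n$ and $\eta_n\vee\eta^j$ have the same atoms, so $S_n(y)\subset S_{\eta^j}(y)$ almost surely there. This gives the second assertion.

(2) Let $|\varphi|'_y=\min_{\psi\in I(y)}|\varphi+\psi|_y$. Both $|\cdot|'_y$ and $\|\cdot\|_y$ are norms on $V(y)/I(y)$. So there is a finite measurable $\kappa\geq1$ with
\[
\kappa(y)^{-1}|\varphi|'_y\leq\|\varphi\|_y\leq\kappa(y)|\varphi|'_y .
\]
By (1), composition with $g^n$ maps $I(y)$ onto $I(b^{-n}y)$. Thus Lemma \ref{lem:jets} gives $|\varphi\circ g^n|'_{b^{-n}y}\geq e^{-\Lambda n}|\varphi|'_y$.

Fix $\kappa_0$ with $\nu(\kappa\leq\kappa_0)>0$. By Birkhoff's theorem, for all large $n$ there is $n'\in[n,2n]$ with $\kappa(b^{-n'}y)\leq\kappa_0$. Then
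\[
\|\varphi\|_{n,y}\geq\|\varphi\|_{n',y}\geq\kappa_0^{-1}\kappa(y)^{-1}e^{-2\Lambda n}\|\varphi\|_y .
\]
The remaining values of $n$ are handled by monotonicity.

(3) The space $V(y)$ contains the coordinates of $H_{h(y)}$. By Proposition \ref{prop:xi}(1), there is a measurable $\tau(y)>0$ such that $\xi(h(y))$ contains every $p\in W(h(y))$ satisfying $|\psi(p)-\psi(h(y))|\leq\tau(y)|\psi|_y$ for all $\psi\in V(y)$.

Fix $\tau_0>0$ with $\nu(\tau\geq\tau_0)>0$. For all large $L$ there is $n\in[L/2,L]$ with $\tau(b^ny)\geq\tau_0$. For $p\in B(y,e^{\lambda L/4})$ and $\psi\in V(b^ny)$, Lemma \ref{lem:jets} gives
\begin{align*}
|\psi(g^np)-\psi(g^nh(y))|&\leq e^{\lambda L/4}\|\psi\circ g^n\|_y\\
&\leq\kappa(y)C_0(h(y))e^{-\lambda L/4}|\psi|_{b^ny}.
\end{align*}
For large $L$ this is at most $\tau_0|\psi|_{b^ny}$. Hence $g^np\in\xi(g^nh(y))$, and so $p\in\xi_{-n}(h(y))\subset\xi_{-L}(h(y))$.
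\end{proof}

By Lemma \ref{lem:norms}(1), the \emph{distortion}
\[
R_j(y)=\min\big\{R\geq0 \;\big|\; \|\varphi\|_y\leq R\|\varphi\|^j_y\text{ for all }\varphi\in V(y)\big\}
\]
is almost surely finite. By \eqref{eq:equiv}, if $y$ and $y'$ lie in the same atom of $\eta$, then
\begin{equation}\label{eq:ball}
h(a^jy')\in B(a^jy,R_j(y)).
\end{equation}

\subsection{Counting plaques}
The next lemma says that a large piece of a leaf meets few plaques within one atom of $\zeta$. This is because $\zeta$ and a few further digits almost determine $h$.

\begin{lemma}\label{lem:count}
For all $\varepsilon,\varepsilon'>0$ there are a set $G\subset Y$ with $\nu(G)>1-\varepsilon$ and a constant $C$ with the following property. For every $L\geq0$, each atom of $\zeta\vee\xi_{-L}$ contains at most $Ce^{\varepsilon'L}$ atoms of $\eta$ that meet $G$.
\end{lemma}

\begin{proof}
Let $\cP$ be given by Lemma \ref{lem:P}, and let $p:Y\to\{1,2,\dots\}$ label its atoms. Since $\zeta_T$ increases to $\epsilon_Y$, there are $\zeta_T$-measurable functions $p_T$ with $\nu(p_T\neq p)\to0$. Let $\cR$ be the partition defined by the function equal to $p$ on $\{p_T\neq p\}$ and to $0$ elsewhere. Then $\cP\leq\zeta_T\vee\cR$. As $H(\cP)<\infty$, dominated convergence gives $H(\cR)\to0$ when $T\to\infty$. We fix $T\geq0$ with $H(\cR)<\varepsilon'$.

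Set $\cR_L=\bigvee_{0\leq i<L}b^{-i}\cR$. We iterate the relation $\xi\leq\xi_{-1}\vee\cP$ and use $b^{-i}\zeta_T\leq\zeta_T$. This gives
\[
\eta\leq\xi_{-L}\vee\zeta_T\vee\cR_L .
\]
By the Shannon--McMillan--Breiman theorem, there are a set $G$ with $\nu(G)>1-\varepsilon$ and a constant $C'$ such that $\nu(\cR_L(y))\geq e^{-\varepsilon'L}/C'$ for all $y\in G$ and $L\geq0$. So at most $C'e^{\varepsilon'L}$ atoms of $\cR_L$ meet $G$. Each atom of $\zeta$ contains $q^T$ atoms of $\zeta_T$, and we may take $C=q^TC'$.
\end{proof}

\subsection{Non-concentration}
We now show that a plaque gives polynomially small measure to a thin neighborhood of a level set of a polynomial. The proof is the usual one of counting good scales.

\begin{lemma}\label{lem:nc}
For every $\varepsilon>0$ there are a set $G\subset Y$ with $\nu(G)>1-\varepsilon$ and constants $C,\delta>0$ with the following property. For a.e.\ $y$, all $\varphi\in V(y)$ with $\|\varphi\|_y=1$, all $c\in\R$ and all $\ell\geq0$,
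\[
\nu^\eta_y\big\{y'\in G \;\big|\; |\varphi(h(y'))-c|\leq e^{-\ell}\big\}\leq Ce^{-\delta\ell}.
\]
\end{lemma}

\begin{proof}
For $\rho\in(0,1/4)$ and an integer $T\geq1$, let $\Omega_{\rho,T}$ be the set of $y$ such that
\[
\nu^\eta_y\big\{y' \;\big|\; \varphi(S_T(y'))\cap[c-\rho,c+\rho]\neq\emptyset\big\}\leq1-\rho
\]
for all $c\in\R$ and all $\varphi\in V(y)$ with $\|\varphi\|_y=1$. This set is a union of atoms of $\eta$, and it is measurable by the projection theorem. It increases as $\rho$ decreases and $T$ increases.

We claim that a.e.\ $y$ lies in some $\Omega_{\rho,T}$. Let $\|\varphi\|_y=1$. There are two points of $S_0(y)$ at which the values of $\varphi$ differ by $1$. They have open neighborhoods $O_1,O_2$ in $S_0(y)$ such that $\varphi'(p_1)-\varphi'(p_2)>1/2$ for all $p_1\in O_1$, $p_2\in O_2$ and all $\varphi'$ near $\varphi$ in $V(y)/I(y)$. An interval of length $2\rho$ therefore misses $\varphi'(O_1)$ or $\varphi'(O_2)$. By \eqref{eq:diam},
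\[
\nu^\eta_y\{y'\mid S_T(y')\subset O_i\}\longrightarrow\nu^\eta_y(h^{-1}O_i)>0\qquad\text{as }T\to\infty .
\]
So the required inequality holds for all $\varphi'$ near $\varphi$, when $\rho$ is small and $T$ is large. The claim follows from the compactness of the unit sphere of $V(y)/I(y)$.

Fix $\Omega=\Omega_{\rho,T}$ with $\nu(\Omega)>1-\varepsilon/4$. Let $G$ be the set of $y'$ such that $C_1(y')\leq C_*$ and
\[
\#\{0\leq i<k\mid b^{-iT}y'\in\Omega\}\geq k/2\qquad\text{for all }k\geq1 .
\]
By the maximal ergodic theorem, $\nu(G)>1-\varepsilon$ if the constant $C_*$ is large.

Now fix $y,\varphi,c,\ell$ as in the statement, and let $J=[c-e^{-\ell},c+e^{-\ell}]$. The sets
\[
A_i=\{y'\in\eta(y)\mid \varphi(S_{iT}(y'))\cap J\neq\emptyset\},\qquad i\geq0,
\]
decrease, and $A_i$ is a union of atoms of $\eta_{iT}$. Call $i$ \emph{active} at $y'$ if
\[
b^{-iT}y'\in\Omega\qquad\text{and}\qquad\rho\|\varphi\|_{iT,y'}\geq e^{-\ell}.
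\]
This condition depends only on $\eta_{iT}(y')$. If it holds, then \eqref{eq:equiv} and the definition of $\Omega$ give $\nu^{\eta_{iT}}_{y'}(A_{i+1})\leq1-\rho$. Let $N_k(y')$ be the number of active indices $i<k$. Then $1_{A_k}(1-\rho)^{-N_k}$ is a supermartingale for the filtration $(\eta_{kT})_{k\geq0}$. Hence
\[
\int_{A_k}(1-\rho)^{-N_k}\,d\nu^\eta_y\leq1 .
\]

We may assume that $\ell$ is large. Let $k$ be the largest integer with $\rho\,C_*^{-1}e^{-2\Lambda kT}\geq e^{-\ell}$. By Lemma \ref{lem:norms}(2), we have $N_k\geq k/2$ on $G\cap\eta(y)$. Moreover, $\varphi(h(y'))\in J$ implies $y'\in A_k$. So the measure to be estimated is at most $(1-\rho)^{k/2}$. Since $k=\ell/(2\Lambda T)+O(1)$, the lemma follows.
\end{proof}

\subsection{The distortion estimate}

\begin{prop}\label{prop:tight}
For every $\varepsilon>0$ there is $R$ such that $\nu(R_j>R)<\varepsilon$ for all $j\in\Z$.
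\end{prop}

\begin{proof}
We apply Lemma \ref{lem:nc} with $\varepsilon/10$ and obtain an exponent $\delta$. We then apply Lemma \ref{lem:count} with $\varepsilon/10$ and $\varepsilon'=\lambda\delta/8$. Let $G$ be the intersection of the two resulting sets with a set of measure greater than $1-\varepsilon/10$ on which $L_0$ is bounded. Below, $C$ denotes constants independent of $j$ and $\ell$.

For a large integer $\ell$ we set $L=\lceil4(\ell+1)/\lambda\rceil$ and
\[
E_{j,\ell}=\{y\in G\cap a^{-j}G\mid e^\ell<R_j(y)\leq e^{\ell+1}\}.
\]
Fix a typical atom $Q$ of $\eta$ that meets $E_{j,\ell}$, and a point $y\in Q\cap E_{j,\ell}$. For every $y'\in Q\cap E_{j,\ell}$, \eqref{eq:ball} and Lemma \ref{lem:norms}(3) give
\[
h(a^jy')\in B(a^jy,e^{\ell+1})\subset\xi_{-L}(h(a^jy)).
\]
Since $a\zeta=\zeta$, we also have $a^jy'\in\zeta(a^jy)$. Thus $a^j(Q\cap E_{j,\ell})$ is contained in $G$ and in one atom of $\zeta\vee\xi_{-L}$. By Lemma \ref{lem:count}, the set $Q\cap E_{j,\ell}$ meets at most $Ce^{\delta\ell/2}$ atoms of $\eta^j$.

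Let $Q'$ be one of these atoms, and let $y'\in Q'\cap Q\cap E_{j,\ell}$. As $R_j(y')>e^\ell$, there is $\varphi\in V(y')$ with $\|\varphi\|_{y'}=1$ and $\|\varphi\|^j_{y'}<e^{-\ell}$. So $\varphi\circ h$ varies by at most $e^{-\ell}$ on $Q'$. By Lemma \ref{lem:nc},
\[
\nu^\eta_y(Q'\cap E_{j,\ell})\leq Ce^{-\delta\ell}.
\]
Summing over $Q'$ and integrating over $Q$, we get $\nu(E_{j,\ell})\leq Ce^{-\delta\ell/2}$. Consequently, for large $\ell_0$ and all $j$,
\[
\nu(R_j>e^{\ell_0})\leq2\nu(Y\setminus G)+C\sum_{\ell\geq\ell_0}e^{-\delta\ell/2}<\varepsilon . \qedhere
\]
\end{proof}

\section{The shape of a leaf}\label{sec:shape}

We pass to the extension of Lemma \ref{lem:ext}. We set $\hat h=h\pi$ and $V(\hat y)=V(\hat h(\hat y))$, and consider
\begin{align*}
D&=\{u\in K\mid \hat h(\hat yu)\in W(\hat h(\hat y))\text{ for a.e. }\hat y\},\\
D_0&=\{u\in K\mid \hat h(\hat yu)=\hat h(\hat y)\text{ for a.e. }\hat y\}.
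\end{align*}
Since $K$ preserves $\hat\nu$, these are subgroups of $K$, and $D_0\subset D$. If $u_i\to u$ in $K$, then $\hat h(\hat yu_i)\to\hat h(\hat yu)$ in measure. In particular, $D_0$ is closed.

\subsection{Translations along the leaves}
The atoms of $\hat\eta=\pi^{-1}\eta$ are contained in $K$-orbits. Let $\sigma_{\hat y}$ be the probability measure on $K$ whose image under $u\mapsto\hat yu$ is $\hat\nu^{\hat\eta}_{\hat y}$. We define
\[
\omega=\int\delta_{\hat y}\times\sigma_{\hat y}\,d\hat\nu(\hat y),\qquad \sigma=\int\sigma_{\hat y}\,d\hat\nu(\hat y).
\]
If $(\hat y,u)$ has law $\omega$, then $\hat y$ and $\hat yu$ both have law $\hat\nu$, and they lie in the same atom of $\hat\eta$.

\begin{lemma}\label{lem:D}
We have $u\in D$ for $\sigma$-a.e.\ $u$.
\end{lemma}

\begin{proof}
Let $\omega_j=(\hat a^j\times{\rm Id})_*\omega$. For continuous functions $\phi$ on $\hat Y$ and $\psi$ on $K$,
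\[
\int\phi\otimes\psi\,d\omega_j=\int\phi(\hat a^j\hat y)\,\sigma_{\hat y}(\psi)\,d\hat\nu(\hat y).
\]
Since $\hat a$ is ergodic, the mean ergodic theorem shows that $N^{-1}\sum_{0\leq j<N}\omega_j$ converges weakly to $\hat\nu\times\sigma$ on the compact space $\hat Y\times K$.

Fix $\varepsilon>0$, and let $R$ be given by Proposition \ref{prop:tight}. Using a measurable frame, we view $H_{\hat h(\hat y)}^{-1}$ as a parametrization $\Phi_{\hat y}:\R^m\to W(\hat h(\hat y))$. The coordinates of $\Phi_{\hat y}^{-1}$ belong to $V(\hat y)$. So there is a closed ball $\Delta\subset\R^m$ such that $B(\pi\hat y,R)\subset\Phi_{\hat y}(\Delta)$ for all $\hat y$ outside a set of measure $\varepsilon$.

By Lusin's theorem, there is a compact set $\hat Y_*$ with $\hat\nu(\hat Y_*)>1-\varepsilon$ on which the maps $\hat h$ and $\hat y\mapsto\Phi_{\hat y}|_\Delta\in C^0(\Delta,M)$ are continuous. Then
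\[
\cC=\{(\hat y,u)\mid \hat y\in\hat Y_*,\ \hat yu\in\hat Y_*,\ \hat h(\hat yu)\in\Phi_{\hat y}(\Delta)\}
\]
is compact. Since $\hat a$ commutes with $K$, both $\hat y$ and $\hat yu$ have law $\hat\nu$ under $\omega_j$. By \eqref{eq:ball} and the choices above, $\omega_j(\cC)\geq1-4\varepsilon$ for every $j$. Hence $(\hat\nu\times\sigma)(\cC)\geq1-4\varepsilon$.

As $\varepsilon$ is arbitrary, we have $\hat h(\hat yu)\in W(\hat h(\hat y))$ for $(\hat\nu\times\sigma)$-a.e.\ $(\hat y,u)$. We conclude by Fubini's theorem.
\end{proof}

\subsection{The group of symmetries}
Let $\Gamma\subset D$ be a countable subgroup. For a.e.\ $\hat y$, the points $\hat h(\hat yv)$, $v\in\Gamma$, lie on the leaf of $\hat h(\hat y)$. We define the \emph{shape} of this configuration as the finite-dimensional space
\[
F^\Gamma(\hat y)=\big\{\,v\mapsto\varphi(\hat h(\hat yv)) \;\big|\; \varphi\in V(\hat y)\big\}\subset\R^\Gamma .
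\]

\begin{lemma}\label{lem:shape}
The space $F^\Gamma(\hat y)$ is almost everywhere equal to a fixed space $F^\Gamma$. This space is invariant under the translations
\[
(\rho(w)\psi)(v)=\psi(w^{-1}v),\qquad w\in\Gamma .
\]
\end{lemma}

\begin{proof}
We have $\hat h((\hat a\hat y)v)=f(\hat h(\hat yv))$, and composition with $f$ maps $V(\hat a\hat y)$ onto $V(\hat y)$. Thus $F^\Gamma(\hat a\hat y)=F^\Gamma(\hat y)$. For each finite set $\Gamma'\subset\Gamma$, the projection of $F^\Gamma(\hat y)$ to $\R^{\Gamma'}$ is an $\hat a$-invariant measurable map to a finite union of Grassmannians. So it is constant. These projections determine the finite-dimensional space $F^\Gamma(\hat y)$, which proves the first assertion.

For $w\in\Gamma$, we have $V(\hat yw^{-1})=V(\hat y)$, because $V$ depends only on the leaf. Hence $F^\Gamma(\hat yw^{-1})=\rho(w)F^\Gamma(\hat y)$, and the second assertion follows.
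\end{proof}

\begin{lemma}\label{lem:countable}
The set $D/D_0$ is countable.
\end{lemma}

\begin{proof}
The dimensions of the spaces $F^\Gamma$ are bounded by that of $V$. Choose $\Gamma_0$ such that $F=F^{\Gamma_0}$ has maximal dimension. For every countable subgroup $\Gamma$ with $\Gamma_0\subset\Gamma\subset D$, the restriction map $F^\Gamma\to F$ is onto, hence an isomorphism. Restriction maps commute with translations by the smaller group. So the representations in Lemma \ref{lem:shape} combine into a homomorphism $\rho:D\to{\rm GL}(F)$.

If $\rho(w)={\rm Id}$, then evaluation at $v=e$ gives $\varphi(\hat h(\hat yw^{-1}))=\varphi(\hat h(\hat y))$ for a.e.\ $\hat y$ and all $\varphi\in V(\hat y)$. Since $V(\hat y)$ separates the points of the leaf, $w\in D_0$. It is therefore enough to prove that $\rho(D)$ is countable.

Suppose that it is not. Choose an uncountable subset of $D$ on which $\rho$ is injective. The graph of $\rho$ over this subset has a non-isolated point, because $K\times{\rm GL}(F)$ is second countable. Taking quotients, we find $u_i\in D$ with
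\[
u_i\to e,\qquad\rho(u_i)\to{\rm Id},\qquad\rho(u_i)\neq{\rm Id}.
\]
Write $\rho(u_i)=\exp X_i$ with $X_i\neq0$ and $X_i\to0$. After passing to a subsequence, we can choose integers $k_i$ such that $k_iX_i$ converges to a small non-zero $X$. Then $w_i=u_i^{k_i}$ satisfies
\[
\rho(w_i)\to\rho_\infty:=\exp X\neq{\rm Id}.
\]
On the other hand, $w_i\to e$, because the open subgroups of $K$ form a basis of neighborhoods of $e$.

Let $\Gamma$ be generated by $\Gamma_0$ and the $u_i$, and identify $F$ with $F^\Gamma$. After passing to a further subsequence, we have for a.e.\ $\hat y$ and all $v\in\Gamma$
\begin{equation}\label{eq:conv}
\hat h(\hat yw_i^{-1}v)\to\hat h(\hat yv)\quad\text{in }M .
\end{equation}
Fix a typical $\hat y$. For $\varphi\in V(\hat y)$, let $\psi_\varphi\in F^\Gamma$ be the function $v\mapsto\varphi(\hat h(\hat yv))$. Then
\begin{equation}\label{eq:conv2}
\varphi(\hat h(\hat yw_i^{-1}v))=(\rho(w_i)\psi_\varphi)(v)\longrightarrow(\rho_\infty\psi_\varphi)(v).
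\end{equation}
Apply \eqref{eq:conv2} to the coordinates of $H_{\hat h(\hat y)}$. It shows that the points $\hat h(\hat yw_i^{-1}v)$ converge in the topology of the leaf. By \eqref{eq:conv}, their limit is $\hat h(\hat yv)$. Every $\varphi\in V(\hat y)$ is continuous on the leaf, so \eqref{eq:conv2} now gives $\rho_\infty\psi_\varphi=\psi_\varphi$ for all $\varphi$. Thus $\rho_\infty={\rm Id}$, a contradiction.
\end{proof}

\subsection{The end of the proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
The group $D_0$ is compact, so $\hat h$ agrees almost everywhere with a map that is exactly invariant under $D_0$. We replace $\hat h$ by this map. This does not change $\hat h(\hat yu)$ for $\omega$-a.e.\ $(\hat y,u)$, since $\hat yu$ has law $\hat\nu$.

By Lemma \ref{lem:D}, for a.e.\ $\hat y$ the measure $\sigma_{\hat y}$ is carried by $D$. By Lemma \ref{lem:countable}, the map $u\mapsto\hat h(\hat yu)$ takes only countably many values on $D$. The image of $\sigma_{\hat y}$ under this map is $h_*\nu^\eta_{\pi\hat y}$. Therefore $h_*\nu^\eta_y$ is purely atomic for a.e.\ $y$.

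In other words, the restriction of $\theta$ to a typical atom of $\eta$ is countable modulo null sets. Since $\eta_n$ increases to $\epsilon_Y$, the martingale theorem gives
\[
p_n(y):=\nu^{\eta_n}_y(\theta(y))\longrightarrow1\qquad\text{for a.e. }y .
\]
But $p_n=p_0\circ b^{-n}$, so all the $p_n$ have the same distribution. Hence $p_0=1$ almost everywhere, as required.
\end{proof}

\end{document}
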